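\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cok}{\operatorname{cok}}

\title{Bounded Multiplicities for Hecke Eigenvalues\\ in the Weight Aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for a fixed level $N$ and a fixed integer $n>1$ prime to $N$, the multiplicities of the eigenvalues of the Hecke operator $T_n$ on cusp forms of weight $k$ are bounded by a constant that depends neither on $k$ nor on the eigenvalue. More generally, the kernels of all nontrivial linear combinations of finitely many given Hecke operators of index prime to $N$ have bounded dimension. The result improves the bound $O(k/\log k)$ of Murty and Sinha and extends to all eigenvalues a theorem of Sardari on the eigenvalue~$0$. The same method gives a necessary and sufficient condition for bounded multiplicities when a finite combination of rotations acts on spherical harmonics.
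\end{abstract}

\section{Introduction}

Much of the arithmetic of modular forms is organized around the operators studied by E.~Hecke in 1937~\cite{hecke}. Let $S_k(\Gamma_1(N))$ be the space of cusp forms of weight $k$ and level $N$. It is the direct sum of the spaces $S_k(N,\psi)$ attached to the Dirichlet characters $\psi$ modulo $N$, and the dimension of $S_k(N,\psi)$ grows linearly in $k$ when $\psi(-1)=(-1)^k$. For $n$ prime to $N$, the Hecke operator $T_n$ acts on $S_k(N,\psi)$ by
\[
(T_nf)(\tau)=n^{k-1}\sum_{ad=n}\psi(a)d^{-k}\sum_{b=0}^{d-1}f\Big(\frac{a\tau+b}{d}\Big).
\]
These operators are diagonalizable, they commute, and a newform is determined by the whole sequence of its eigenvalues. It is much less clear how many forms can share a \emph{single} eigenvalue. In other words, one would like to know the size of
\[
m(k,N,n;t):=\dim\{f\in S_k(\Gamma_1(N))\colon T_nf=tf\},\qquad n>1,\quad t\in\C .
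\]
Maeda's conjecture~\cite{maeda}, in its usual form, asserts that the characteristic polynomial of $T_n$ is irreducible in level one. It would imply that $m(k,1,n;t)\leq 1$.

The known upper bounds are far from this prediction. In 1997, Serre~\cite{serre} and Conrey, Duke and Farmer~\cite{cdf} proved that, for a prime $\ell$, the normalized eigenvalues of $T_\ell$ become equidistributed with respect to a continuous measure. It follows that the multiplicities are $o(k)$. Murty and Sinha~\cite{murty} made the equidistribution effective and deduced the bound $O(k/\log k)$ for forms with trivial character. As far as we know, this order of magnitude has remained the best one valid for all eigenvalues.

Better bounds are available for special values of $t$. The number of forms of bounded slope is bounded independently of the weight (see~\cite{wan}). This controls $m(k,N,\ell;t)$ when $t\neq0$, but only in terms of the $\ell$-adic valuation of $t$, and that valuation can be as large as a constant times $k$. Sardari~\cite{sardari} proved that the number of newforms of level $N$ and even weight $k$ annihilated by $T_\ell$ is bounded independently of $k$, for $\ell\geq5$. Calegari and Sardari~\cite{calegari} then showed that, for odd $\ell$, only finitely many forms of level $N$ and even weight without complex multiplication are annihilated by $T_\ell$. These two results rest on special properties of the eigenvalue~$0$.

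A parallel question arises on the sphere. A finite linear combination of rotations acts on the spherical harmonics of each degree, and the degree plays the role of the weight. The operators of Lubotzky, Phillips and Sarnak~\cite{lps} are of this kind, and the spectra of general ones were investigated by Gamburd, Jakobson and Sarnak~\cite{gjs}.

Two steps of our proof have counterparts in a different subject. In~\cite{gmp}, Guella, Menegatto and Peron characterized the strictly positive definite isotropic kernels on $S^1\times S^m$. Their task was to decide when a finite combination of point evaluations can vanish on a prescribed family of harmonics. They sort the points by their position on the sphere, so that only sums over the circle are left, and these sums are governed by arithmetic progressions~\cite[Section~2]{gmp}. In the decisive step~\cite[Theorem~3.9]{gmp}, they select the largest diagonal term of a supposed relation and divide by it. The decay of the normalized Gegenbauer polynomials shows that the other terms cannot cancel it. We use similar steps in order to bound the dimension of a kernel. The projective line takes the place of the sphere and the automorphy factor takes the place of the circle. Both the sorting and the selection of the largest term are carried out with a $p$-adic absolute value, for an auxiliary prime $p$.

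The $p$-adic setting also has a history. Ardakov and Wadsley~\cite{ardakov} proved that Verma modules are faithful over Iwasawa algebras. In his work on Bianchi modular forms, Fu~\cite{fu} combined a statement of this type with the compactness of the space of $p$-adic weights. His results imply that one given nonzero element of the Iwasawa algebra of the first congruence subgroup of $\SL_2(\Z_p)$ has kernels of bounded dimension on the symmetric powers. Guerrero S\'anchez and Souza~\cite{souza} used Fu's work, together with a method of Farkas and Linnell~\cite{farkas}, to estimate the ranks of one given matrix over the group ring of $\SL_2(\C)$. In both papers the constants depend on the given element or matrix. This is not enough for $T_n-t$, because the relevant values of $t$ change with the weight and lie in no fixed extension of $\Q_p$. The estimate we need must be uniform in the coefficients.

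The paper is organized as follows. In Section~\ref{section2}, we prove such a uniform estimate. In Section~\ref{section3}, we apply it to cusp forms and obtain our main result, Theorem~\ref{main}, a particular case of which is
\[
\sup_{k\geq1}\ \sup_{t\in\C}\ m(k,N,n;t)<\infty,\qquad n>1,\quad \gcd(n,N)=1 .
\]
The bound depends on $N$ and $n$, and we do not make it explicit. In Section~\ref{section4}, we settle the corresponding question for combinations of rotations.

\section{Abstract rank estimates}\label{section2}

In this section, we estimate the ranks of matrices of $p$-adic measures acting on spaces of polynomials. Modular forms will not appear until Section~\ref{section3}.

Let $p$ be an odd prime and let $\Omega$ be an algebraic closure of $\Q_p$. We normalize the absolute value by $|p|=1/p$, so that $|\Omega^\times|=p^{\Q}$. The entries of a $2\times2$ matrix $g$ will be written $a_g$, $b_g$, $c_g$, $d_g$, and we put
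\[
j(g,x)=c_gx+d_g,\qquad gx=\frac{a_gx+b_g}{c_gx+d_g}.
\]
For an integer $w\geq0$, let $V_w$ be the space of polynomials in $\Omega[x]$ of degree at most $w$. Invertible matrices act on it on the right by $(P|g)(x)=j(g,x)^wP(gx)$. We will work with the group
\[
H=\{h\in \SL_2(\Z_p)\colon h\equiv I \bmod p\}.
\]
Let $\Lambda$ be the convolution algebra of bounded $\Q_p$-valued measures on $H$. As a normed space, it is the dual of the space of continuous functions $H\to\Q_p$. It contains the group ring $\Q_p[H]$, and $V_w$ is a right module over $\Omega\otimes\Lambda$ through $P|\mu=\int P|h\,d\mu(h)$. Unadorned tensor products in this section are over $\Q_p$.

We need one structural fact, which goes back to Lazard: \emph{for every finite extension $K$ of $\Q_p$, the ring $K\otimes\Lambda$ is a left and right Noetherian domain}. Indeed, $H$ is a uniform pro-$p$ group and $\Lambda=\Z_p[[H]][1/p]$. The completed group algebra of $H$ over a finite field of characteristic $p$ has a complete filtration whose graded ring is a polynomial ring~\cite[Section~7.4]{ddms}, and the two properties lift from there. In particular, $\Omega\otimes\Lambda$ is a domain.

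Write $K\langle x\rangle$ for the ring of power series over $K$ whose coefficients tend to $0$, and $\|F\|$ for the largest absolute value of a coefficient of $F$. Then $\|F'\|\leq\|F\|$, and $|F(x_0)|\leq\|F\|$ for all $x_0\in\Omega$ with $|x_0|\leq1$. Equality holds for some such $x_0$, because the residue field of $\Omega$ is infinite.

If $h\in H$, then $\|j(h,x)-1\|\leq1/p$ and $\|hx-x\|\leq1/p$. Thus the binomial series defines an element $j(h,x)^\kappa$ of $\Q_p\langle x\rangle$ of norm $1$ for each $\kappa\in\Z_p$, and this element depends continuously on $(\kappa,h)$. For $\mu\in\Lambda$, define
\[
B_m(\kappa,\mu)=\frac1{m!}\int_H j(h,x)^\kappa(hx-x)^m\,d\mu(h)\in\Q_p\langle x\rangle,\qquad m=0,1,\ldots .
\]
These series are continuous in $\kappa$. Since $|m!|\geq p^{-m/(p-1)}$ and $p\geq3$, they satisfy
\begin{equation}\label{decay}
\|B_m(\kappa,\mu)\|\leq p^{-m/2}\|\mu\|.
\end{equation}
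Taylor's formula gives, for every polynomial $P$,
\begin{equation}\label{taylor}
\int_H j(h,x)^\kappa P(hx)\,d\mu(h)=\sum_{m\geq0}B_m(\kappa,\mu)P^{(m)}(x).
\end{equation}
If $\kappa=w$ and $P\in V_w$, the left-hand side is $P|\mu$. We extend $B_m(\kappa,\cdot)$ and~\eqref{taylor} to $\Omega\otimes\Lambda$ by linearity.

The first lemma is a form of the faithfulness theorem of~\cite{ardakov} for $\SL_2$ (see also~\cite{fu}). We prove it directly, by sorting the elements of $H$ according to where they send a point of the line. Multiplication by locally constant functions is also the main tool in~\cite{ardakov}.

\begin{Lemma}\label{separation}
Let $\kappa\in\Z_p$ and $\mu\in\Lambda$. If $B_m(\kappa,\mu)=0$ for all $m$, then $\mu=0$.
\end{Lemma}

\begin{proof}
Let $\mathcal I$ be the set of all $\nu\in\Lambda$ such that $\int j(h,x)^\kappa P(hx)\,d\nu(h)=0$ for every $P\in\Q_p[x]$. By~\eqref{taylor}, $\mu\in\mathcal I$. Fix $\nu\in\mathcal I$, a point $x_0\in\Z_p$ and a disc $D=y+p^e\Z_p$ in $\Z_p$. We claim that the restriction $\nu'$ of $\nu$ to the open and closed set $\{h\colon hx_0\in D\}$ belongs to $\mathcal I$.

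By Mahler's theorem, the polynomials are uniformly dense in the continuous functions $\Z_p\to\Q_p$. Since $\nu$ is bounded, it follows that
\[
\int_H j(h,x)^\kappa\, 1_D(hx)P(hx)\,d\nu(h)=0,\qquad x\in\Z_p,\quad P\in\Q_p[x].
\]
Now $hx-hx_0=(x-x_0)/(j(h,x)j(h,x_0))$, so $1_D(hx)=1_D(hx_0)$ for all $h\in H$ whenever $x\in x_0+p^e\Z_p$. Hence the series $\int j(h,x)^\kappa P(hx)\,d\nu'(h)\in\Q_p\langle x\rangle$ has infinitely many zeros in $\Z_p$. By Strassmann's theorem it is zero, which proves the claim.

Apply the claim three times, with $x_0=0,1,2$, and then take $P=1$ and $x=0$. We find that the measure $j(h,0)^\kappa\mu$ vanishes on every set of the form
\[
\{h\in H\colon h0\in D_0,\ h1\in D_1,\ h2\in D_2\},
\]
where $D_0$, $D_1$, $D_2$ are discs. A fractional linear map is determined by its values at three points, and $-I\notin H$. Therefore $h\mapsto(h0,h1,h2)$ embeds the compact group $H$ in $\Z_p^3$, and the indicator functions of these sets span the locally constant functions on $H$. Thus $j(h,0)^\kappa\mu=0$. Since $j(h,0)^\kappa$ is a continuous function with unit values, $\mu=0$.
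\end{proof}

Next, we split the weights into finitely many arithmetic progressions in order to make the previous lemma uniform. Compactness in the weight is used in a similar way in~\cite{fu}. The point here is that the coefficients range over all of $\Omega$, which is not locally compact. For $c\in\Omega^s$, put $|c|=\max_i|c_i|$.

\begin{Lemma}\label{progressions}
Let $e_1,\ldots,e_s\in\Lambda$ be linearly independent and of norm at most $1$. There exists $\varepsilon>0$ such that
\[
\max_{m}\Big\|B_m\Big(\kappa,\sum_{i=1}^sc_ie_i\Big)\Big\|\geq\varepsilon|c|,\qquad \kappa\in\Z_p,\quad c\in\Omega^s .
\]
\end{Lemma}

\begin{proof}
The coefficient of a given power of $x$ in $B_m(\kappa,\sum c_ie_i)$ is a linear form in $c$. Its coefficients depend continuously on $\kappa$, and they lie in $\Z_p$ by~\eqref{decay}. Fix $\kappa_0\in\Z_p$. By Lemma~\ref{separation}, these forms have no common nonzero zero in $\Q_p^s$ when $\kappa=\kappa_0$. So we can select $s$ of them whose matrix $M(\kappa)$ is invertible at $\kappa_0$. Then $|\det M(\kappa)|$ is a positive constant on some residue class $\kappa_0+p^e\Z_p$. The adjugate of $M(\kappa)$ has entries in $\Z_p$, whence
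\[
|M(\kappa)c|\geq|\det M(\kappa)|\,|c|,\qquad c\in\Omega^s .
\]
Finitely many such residue classes cover $\Z_p$, and we take for $\varepsilon$ the least of the corresponding constants.
\end{proof}

We now come to the selection of the largest term. The lemma is of a kind familiar in the theory of $p$-adic differential equations, and we arrange its proof after that of~\cite[Theorem~3.9]{gmp}.

\begin{Lemma}\label{dominant}
Let $K$ be a finite extension of $\Q_p$, let $B_0,B_1,\ldots\in K\langle x\rangle$ and let $R>1$. Assume that there is an index $m_0$ with
\[
\|B_m\|R^m<\|B_{m_0}\|R^{m_0},\qquad m\neq m_0 .
\]
Then the polynomials $P\in\Omega[x]$ satisfying $\sum_mB_mP^{(m)}=0$ form a space of dimension at most $m_0$.
\end{Lemma}

\begin{proof}
Choose $x_0\in\Omega$ with $|x_0|\leq1$ and $|B_{m_0}(x_0)|=\|B_{m_0}\|$. Given a solution $P$, put $y_i=P^{(i)}(x_0)$. It suffices to show that $P=0$ whenever $y_i=0$ for all $i<m_0$.

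Suppose that these $y_i$ vanish but $P\neq0$. Select an index $i_0$ at which $|y_i|R^{-i}$ is largest. Then $y_{i_0}\neq0$, so $q:=i_0-m_0$ is nonnegative. Differentiate the equation $q$ times, evaluate at $x_0$ and divide by $B_{m_0}(x_0)y_{i_0}$. The result is
\[
0=1+\sum_{\substack{m\geq0,\ 0\leq i\leq q\\ (m,i)\neq(m_0,0)}}\binom qi\frac{B_m^{(i)}(x_0)\,y_{m+q-i}}{B_{m_0}(x_0)\,y_{i_0}},
\]
in which only finitely many terms are nonzero. By the choice of $i_0$, the term indexed by $(m,i)$ has absolute value at most
\[
\frac{\|B_m\|}{\|B_{m_0}\|}\,R^{m+q-i-i_0}=\frac{\|B_m\|R^m}{\|B_{m_0}\|R^{m_0}}\,R^{-i}<1 .
\]
By the ultrametric inequality, the sum has absolute value less than $1$. This is a contradiction.
\end{proof}

The last two lemmas give a bound for single measures.

\begin{Proposition}\label{scalar}
Let $E$ be a finite-dimensional subspace of $\Lambda$. There exists a constant $C_E$ such that
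\[
\dim\{P\in V_w\colon P|\mu=0\}\leq C_E,\qquad w\geq0,\quad \mu\in(\Omega\otimes E)\setminus\{0\}.
\]
\end{Proposition}

\begin{proof}
Take a basis $e_1,\ldots,e_s$ of $E$ consisting of measures of norm at most $1$, and let $\varepsilon$ be as in Lemma~\ref{progressions}. After scaling, we may assume that $\mu=\sum c_ie_i$ with $|c|=1$. The series $B_m=B_m(w,\mu)$ have their coefficients in the finite extension $\Q_p(c_1,\ldots,c_s)$.

Fix $R=p^\eta$, with $\eta$ irrational and $0<\eta<1/4$. Since $\|B_m\|\in p^\Q\cup\{0\}$, the nonzero numbers among the $\|B_m\|R^m$ are distinct. By~\eqref{decay}, $\|B_m\|R^m\leq p^{-m/4}$. So the largest of these numbers is attained at a unique index $m_0$, and
\[
\varepsilon\leq\|B_{m_0}\|R^{m_0}\leq p^{-m_0/4}.
\]
By~\eqref{taylor} and Lemma~\ref{dominant}, the kernel has dimension at most $m_0\leq4\log_p(1/\varepsilon)$.
\end{proof}

A $u\times v$ matrix $A$ over $\Omega\otimes\Lambda$ defines a linear map $V_w^u\to V_w^v$ by right multiplication on rows. We write $\rank_wA$ for its rank and $\cok_wA=v(w+1)-\rank_wA$ for the dimension of its cokernel. To pass from single measures to matrices, we clear denominators in a division ring of fractions, as in~\cite{farkas,souza}. Uniformity is preserved by doing so over each subvariety of the space of coefficients.

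\begin{Theorem}\label{ranks}
Let $E$ be a finite-dimensional subspace of $\Lambda$ and let $u,v\geq1$. There exists a constant $C$ with the following property. For every $u\times v$ matrix $A$ with entries in $\Omega\otimes E$, there is an integer $\rho(A)$ such that
\begin{equation}\label{rankbound}
|\rank_wA-\rho(A)(w+1)|\leq C,\qquad w=0,1,\ldots .
\end{equation}
\end{Theorem}

\begin{proof}
The matrices in question form an affine space over $\Omega$. Let $Y$ be an irreducible closed subvariety of this space. We will find a nonempty open subset $Y_0$ of $Y$ on which~\eqref{rankbound} holds with a single constant. The theorem then follows by induction on $\dim Y$, because $Y\setminus Y_0$ is a finite union of irreducible closed subvarieties of smaller dimension.

Let $\Omega[Y]$ be the coordinate ring of $Y$ and put $\mathcal R=\Omega[Y]\otimes\Lambda$. Evaluation at a point $A\in Y$ is a ring homomorphism $\mathcal R\to\Omega\otimes\Lambda$, written $s\mapsto s(A)$. A nonzero $s\in\mathcal R$ has the form $\sum_i\varphi_i\otimes\mu_i$, with linearly independent $\mu_i\in\Lambda$ and nonzero $\varphi_i\in\Omega[Y]$. Thus $s(A)\neq0$ on a nonempty open subset of $Y$, and all the values $s(A)$ lie in $\Omega\otimes E'$ for one finite-dimensional subspace $E'$ of $\Lambda$. Since $Y$ is irreducible and $\Omega\otimes\Lambda$ is a domain, $\mathcal R$ is a domain.

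Moreover, $\mathcal R$ is the directed union of the rings $\mathcal A\otimes\Lambda$, where $\mathcal A$ runs over the finitely generated $\Q_p$-subalgebras of $\Omega[Y]$. These rings are Noetherian by Hilbert's basis theorem, so they are left and right Ore domains. Hence $\mathcal R$ is a left and right Ore domain too, and it has a division ring of fractions $\mathcal Q$.

Let $\mathbf A$ be the $u\times v$ matrix over $\mathcal R$ whose value at each $A\in Y$ is $A$ itself, and let $\rho$ be its rank over $\mathcal Q$. If $\rho=0$, there is nothing to prove. Otherwise, there are matrices over $\mathcal Q$ with $X_0\mathbf AX_0'=I_\rho$ and $\mathbf A=U_0U_0'$, where $U_0$ has $\rho$ columns. Take common denominators on the left for $X_0$ and $U_0$, and on the right for $X_0'$ and $U_0'$. This produces matrices $X$, $X'$, $U$, $U'$ over $\mathcal R$ and nonzero elements $s_1,s_2,s_3\in\mathcal R$ such that
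\begin{equation}\label{cleared}
X\mathbf AX'=s_1I_\rho,\qquad s_2\mathbf As_3=UU',
\end{equation}
where $U$ has $\rho$ columns.

Let $Y_0$ be the nonempty open set on which $s_1$, $s_2$, $s_3$ are all nonzero. By Proposition~\ref{scalar}, there is a constant $C_0$ such that the kernel of $s_i(A)$ on $V_w$ has dimension at most $C_0$, for all $i$, all $w$ and all $A\in Y_0$. Evaluating~\eqref{cleared} at $A\in Y_0$, we obtain
\[
\rank_wA\geq\rho(w+1-C_0),\qquad \rank_wA-(u+v)C_0\leq\rho(w+1).
\]
Thus~\eqref{rankbound} holds on $Y_0$, with $\rho(A)=\rho$ and the constant $(u+v)C_0$.
\end{proof}

We will use the theorem in the following form.

\begin{Corollary}\label{alternative}
Let $E$, $u$, $v$ and $C$ be as in Theorem~\ref{ranks}, and let $A$ be a $u\times v$ matrix with entries in $\Omega\otimes E$. The following assertions are equivalent:
\begin{enumerate}\itemsep=0pt
\item[$(i)$] $\cok_wA\leq C$ for all $w\geq0$;
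\item[$(ii)$] $\liminf_{w\to\infty}(\cok_wA)/(w+1)=0$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Clearly $(i)$ implies $(ii)$. By~\eqref{rankbound}, $(\cok_wA)/(w+1)$ tends to $v-\rho(A)$. So $(ii)$ forces $\rho(A)=v$, and then $(i)$ follows from~\eqref{rankbound}.
\end{proof}

Observe that $(ii)$ concerns one matrix at a time and involves no rate of convergence, whereas the constant in $(i)$ is the same for all the matrices.

\section[Bounds for multiplicities on cusp forms]{Bounds for multiplicities on $\boldsymbol{S_k(\Gamma_1(N))}$}\label{section3}

Here we describe the kernels of Hecke operators by matrices of the kind just considered. Throughout the section, \emph{$N$ is a fixed positive integer and $\mathcal N$ is a fixed finite set of positive integers prime to $N$}. The weight $k$ is at least $2$ unless we say otherwise, and $w=k-2$.

For a rational matrix $g$ of positive determinant, put $(f|_kg)(\tau)=(\det g)^{k-1}j(g,\tau)^{-k}f(g\tau)$. If $n$ is prime to $M$, let $\Delta_n(M)$ be the set of integral matrices $\alpha$ of determinant $n$ with $M\mid c_\alpha$. The definition of $T_n$ can be written in the form~\cite[Section~4.5]{miyake}
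\begin{equation}\label{heckedef}
T_nf=\sum_{\alpha\in\Gamma_0(M)\backslash\Delta_n(M)}\psi(a_\alpha)\,f|_k\alpha,\qquad f\in S_k(M,\psi).
\end{equation}

Our first step is to raise the level, so that all the matrices involved become scalar multiples of elements of $H$. Choose a prime $p\equiv1\bmod 8N\prod_{n\in\mathcal N}n$. By quadratic reciprocity and Hensel's lemma, each $n\in\mathcal N$ has a square root $\sigma_n\in\Z_p^\times$. We fix a field isomorphism between $\Omega$ and $\C$ and use it to identify the two fields. In $\C$ we have $\sigma_n=\pm\sqrt n$. Let $u_n$ be an integer with $u_n\equiv1\bmod N$ and $u_n\equiv\sigma_n\bmod p$. Define
\[
\Gamma=\Gamma_1(N)\cap\Gamma(p),\qquad \Delta_n'=\{\alpha\in\Delta_n(Np)\colon a_\alpha\equiv u_n\bmod Np,\ \ p\mid b_\alpha\}.
\]
The set $\Delta_n'$ is stable under left and right multiplication by $\Gamma$. Its elements are congruent to $\sigma_nI$ modulo $p$, so that
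\begin{equation}\label{inH}
\Gamma\subset H,\qquad \sigma_n^{-1}\Delta_n'\subset H .
\end{equation}
For $f\in S_k(\Gamma)$, put $T_n'f=\sum_{\alpha\in\Gamma\backslash\Delta_n'}f|_k\alpha$. The next lemma shows that this sum is finite and compares $T_n'$ with the usual operator.

\begin{Lemma}\label{level}
Let $n\in\mathcal N$.
\begin{enumerate}\itemsep=0pt
\item[$(i)$] The operator $T_n'$ agrees with $T_n$ on the subspace $S_k(\Gamma_1(N))$ of $S_k(\Gamma)$.
\item[$(ii)$] Let $\beta=\operatorname{diag}(p,1)$. The map $f\mapsto f|_k\beta$ is an isomorphism from $S_k(\Gamma)$ onto the direct sum of the spaces $S_k(Np^2,\psi)$, where $\psi$ runs over the characters modulo $Np$. On the summand attached to $\psi$, it transforms $T_n'$ into $\psi(u_n)^{-1}T_n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Given $\alpha\in\Delta_n(N)$, choose $\gamma\in \SL_2(\Z)$ congruent to $\operatorname{diag}(u_n,nu_n^{-1})\alpha^{-1}$ modulo $Np$. Then $\gamma\in\Gamma_0(N)$ and $\gamma\alpha\in\Delta_n'$. If two elements of $\Delta_n'$ differ on the left by an element of $\SL_2(\Z)$, reduction modulo $Np$ shows that this element lies in $\Gamma$. Hence representatives for $\Gamma\backslash\Delta_n'$ are also representatives for $\Gamma_0(N)\backslash\Delta_n(N)$. Since $u_n\equiv1\bmod N$, assertion $(i)$ follows from~\eqref{heckedef}.

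Conjugation $g\mapsto\beta^{-1}g\beta$ divides $b_g$ by $p$ and multiplies $c_g$ by $p$. Therefore
\begin{gather*}
\beta^{-1}\Gamma\beta=\{\gamma\in\Gamma_0(Np^2)\colon a_\gamma\equiv1\bmod Np\},\\
\beta^{-1}\Delta_n'\beta=\{\alpha\in\Delta_n(Np^2)\colon a_\alpha\equiv u_n\bmod Np\}.
\end{gather*}
The first equality gives the decomposition in $(ii)$. The map $\gamma\mapsto a_\gamma$ sends $\Gamma_0(Np^2)$ onto $(\Z/Np\Z)^\times$. So every coset in $\Gamma_0(Np^2)\backslash\Delta_n(Np^2)$ meets $\beta^{-1}\Delta_n'\beta$ in exactly one coset of $\beta^{-1}\Gamma\beta$. The rest of $(ii)$ now follows from~\eqref{heckedef}.
\end{proof}

For $c=(c_n)\in\C^{\mathcal N}$, we will employ the notation
\[
\theta_k(c)=\sum_{n\in\mathcal N}c_n\sigma_n^{-w}T_n',\qquad D_k(c)=\dim\{f\in S_k(\Gamma)\colon\theta_k(c)f=0\}.
\]
The Eichler--Shimura isomorphism allows us to estimate $D_k(c)$ through a matrix that does not depend on the weight.

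\begin{Lemma}\label{matrix}
There are a finite-dimensional subspace $E$ of $\Lambda$, an integer $r$, and $(r+1)\times r$ matrices $A(c)$, $c\in\C^{\mathcal N}$, with entries in $\Omega\otimes E$, such that
\[
D_k(c)\leq\cok_wA(c)\leq D_k(c)+D_k(\bar c)+\nu,\qquad k\geq2,
\]
where $\nu$ is the number of cusps of $\Gamma$.
\end{Lemma}

\begin{proof}
Let $Z^1$ be the space of maps $z\colon\Gamma\to V_w$ satisfying $z(\gamma\delta)=z(\gamma)|\delta+z(\delta)$. Let $H^1$ be its quotient by the coboundaries $\gamma\mapsto P|\gamma-P$. Fix representatives $\alpha_i$ for $\Gamma\backslash\Delta_n'$. For $\gamma\in\Gamma$, write $\alpha_i\gamma=\gamma_i\alpha_{i'}$ with $\gamma_i\in\Gamma$. The formula
\begin{equation}\label{cocycle}
(T_n'z)(\gamma)=\sum_iz(\gamma_i)|\alpha_{i'}
\end{equation}
defines an operator on $Z^1$ that preserves the coboundaries.

Fix $\tau_0$ in the upper half-plane, and attach to $f\in S_k(\Gamma)$ the cocycle
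\[
z_f(\gamma)=\int_{\gamma^{-1}\tau_0}^{\tau_0}f(\tau)(x-\tau)^w\,d\tau .
\]
We use the following form of the Eichler--Shimura theorem~\cite[Sections~8.1--8.3]{shimura}. The map $f\mapsto[z_f]$ is injective and commutes with $T_n'$. The direct sum of its image and the complex conjugate of its image is the parabolic cohomology, which has codimension at most $\nu$ in $H^1$.

The operator~\eqref{cocycle} commutes with complex conjugation and the numbers $\sigma_n$ are real. Hence the kernel of $\theta_k(c)$ on the parabolic cohomology has dimension $D_k(c)+D_k(\bar c)$. It remains to find $A(c)$ such that the kernel of $\theta_k(c)$ on $H^1$ has dimension $\cok_wA(c)$.

The group $\Gamma$ is torsion-free and of finite index in $\SL_2(\Z)$, so it is free on finitely many generators $s_1,\ldots,s_r$. The map $z\mapsto(z(s_1),\ldots,z(s_r))$ identifies $Z^1$ with $V_w^r$. Under this identification, the coboundaries form the image of the $1\times r$ matrix $A_0=(s_1-1,\ldots,s_r-1)$. The cocycle relation gives $z(\gamma)=\sum_iz(s_i)|\partial_i\gamma$, with elements $\partial_i\gamma\in\Z[\Gamma]$ that depend neither on $z$ nor on $w$. By~\eqref{cocycle}, $T_n'$ therefore acts on $V_w^r$ through an $r\times r$ matrix, independent of $w$, whose entries are integral combinations of elements of $\Delta_n'$.

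Replace each such element $\alpha$ with $\sigma_n^{-1}\alpha$, and call the resulting matrix $A_n$. By~\eqref{inH}, the entries of $A_0$ and of the $A_n$ lie in $\Z[H]$. Let $E$ be their span. Since $P|\alpha=\sigma_n^w\,P|(\sigma_n^{-1}\alpha)$, the matrix $A_n$ represents $\sigma_n^{-w}T_n'$ on $Z^1$. Put
\[
A(c)=\begin{pmatrix}\sum_{n\in\mathcal N}c_nA_n\\ A_0\end{pmatrix}.
\]
The cokernel of $A(c)$ is the quotient of $Z^1$ by the sum of $\theta_k(c)Z^1$ and the coboundaries. This is the cokernel of $\theta_k(c)$ on the finite-dimensional space $H^1$, which has the same dimension as the kernel.
\end{proof}

To verify condition $(ii)$ of Corollary~\ref{alternative}, we use Serre's equidistribution argument. Its input is the following consequence of the Eichler--Selberg trace formula~\cite[Section~4]{serre}. If $M$, an even character $\psi$ modulo $M$, and an integer $n$ prime to $M$ are fixed, then, as $k\to\infty$ through even integers,
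\begin{equation}\label{trace}
\frac{\operatorname{tr}\big(T_n\mid S_k(M,\psi)\big)}{n^{(k-1)/2}\dim S_k(M,\psi)}\longrightarrow
\begin{cases}\psi(\sqrt n)\,n^{-1/2},& n\text{ a square},\\ 0,&\text{otherwise}.\end{cases}
\end{equation}
This is where the decay of the normalized Gegenbauer polynomials enters. The elliptic terms of the trace formula are fixed multiples of their values at interior points of $[-1,1]$.

\begin{Lemma}\label{sparse}
If $c\neq0$ is fixed, then $D_k(c)/k\to0$ as $k\to\infty$ through even integers.
\end{Lemma}

\begin{proof}
By Lemma~\ref{level}$(ii)$, it suffices to treat one space $S_k(M,\psi)$, with $M=Np^2$ and $\psi$ even. Let $L$ be the set of primes dividing some element of $\mathcal N$, and fix a square root $\eta_\ell$ of $\psi(\ell)$ for each $\ell\in L$. Choose a basis of $S_k(M,\psi)$ consisting of common eigenvectors of the $T_\ell$, $\ell\in L$. Write the eigenvalue of $T_\ell$ on a basis vector $f$ as $\ell^{(k-1)/2}\eta_\ell x_\ell(f)$. By Deligne's theorem, the point $x(f)=(x_\ell(f))_{\ell\in L}$ lies in $[-2,2]^L$.

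Define polynomials $X_e$ by $X_0=1$, $X_1=x$ and $X_{e+1}=xX_e-X_{e-1}$. By the Hecke relations, the eigenvalue of $T_n$ on $f$, for $n=\prod_{\ell\in L}\ell^{e_\ell}$, is
\begin{equation}\label{cheb}
n^{(k-1)/2}\prod_{\ell\in L}\eta_\ell^{e_\ell}X_{e_\ell}(x_\ell(f)).
\end{equation}
On the other hand, the probability measure
\[
d\mu_\ell(x)=\frac{\ell+1}{\pi}\,\frac{\sqrt{1-x^2/4}}{(\ell^{1/2}+\ell^{-1/2})^2-x^2}\,dx
\]
on $[-2,2]$ satisfies $\int X_e\,d\mu_\ell=\ell^{-e/2}$ for even $e$, and $\int X_e\,d\mu_\ell=0$ for odd $e$~\cite[Section~2]{serre}. The products $\prod_\ell X_{e_\ell}(x_\ell)$ form a basis of the polynomials in the $x_\ell$. So~\eqref{trace} and~\eqref{cheb} show that the points $x(f)$ become equidistributed with respect to $\prod_\ell\mu_\ell$.

For even $k$, we have $\sigma_n^{-w}=n^{-(k-2)/2}$. By Lemma~\ref{level}$(ii)$ and~\eqref{cheb}, the eigenvalue of $\theta_k(c)$ on $f$ is $Q(x(f))$, where
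\[
Q=\sum_{n\in\mathcal N}c_n\,n^{1/2}\,\psi(u_n)^{-1}\prod_{\ell\in L}\eta_\ell^{e_\ell(n)}X_{e_\ell(n)}(x_\ell)
\]
and $e_\ell(n)$ is the exponent of $\ell$ in $n$. This polynomial is nonzero and independent of $k$. Its zero set in $[-2,2]^L$ is closed and has measure zero. Consequently, the proportion of basis vectors annihilated by $\theta_k(c)$ tends to $0$. Since $\dim S_k(M,\psi)=O(k)$, the lemma follows.
\end{proof}

All the ingredients for the main result are now in place.

\begin{Theorem}\label{main}
Let $N\geq1$ and let $\mathcal N$ be a finite set of positive integers prime to $N$. There exists a constant $C=C(N,\mathcal N)$ such that
\[
\dim\Big\{f\in S_k(\Gamma_1(N))\colon\sum_{n\in\mathcal N}c_nT_nf=0\Big\}\leq C
\]
for every weight $k\geq1$ and every nonzero $(c_n)\in\C^{\mathcal N}$.
\end{Theorem}

\begin{proof}
Let $C$ be the constant of Corollary~\ref{alternative} for the space $E$ and the matrix size given by Lemma~\ref{matrix}. Fix $c\neq0$. Lemma~\ref{sparse}, applied to $c$ and to $\bar c$, and the second inequality in Lemma~\ref{matrix} show that $(\cok_wA(c))/(w+1)\to0$ along the even integers. Corollary~\ref{alternative} and the first inequality in Lemma~\ref{matrix} then yield
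\[
D_k(c)\leq\cok_wA(c)\leq C,\qquad k\geq2 .
\]
This holds for weights of both parities, and $C$ does not depend on $c$.

Now let $k\geq2$ and a nonzero vector $(c_n)$ be given. Apply the bound above to the vector $(c_n\sigma_n^w)$. It says that the kernel of $\sum c_nT_n'$ on $S_k(\Gamma)$ has dimension at most $C$. By Lemma~\ref{level}$(i)$, this kernel contains the space in the statement. Finally, the weight $k=1$ is covered by enlarging $C$ to at least $\dim S_1(\Gamma_1(N))$.
\end{proof}

Taking $\mathcal N=\{1,n\}$, we obtain the bound announced in the Introduction.

\begin{Corollary}\label{mult}
Let $n>1$ be prime to $N$. There exists a constant $C=C(N,n)$ such that $m(k,N,n;t)\leq C$ for all $k\geq1$ and all $t\in\C$. In particular, $T_n$ has at least $C^{-1}\dim S_k(\Gamma_1(N))$ distinct eigenvalues on $S_k(\Gamma_1(N))$.
\end{Corollary}

The theorem also limits the algebraic relations among eigenvalues at different primes. We write $a_f(\ell)$ for the eigenvalue of $T_\ell$ on a newform $f$.

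\begin{Corollary}\label{hyper}
Let $\ell_1,\ldots,\ell_s$ be distinct primes not dividing $N$, and let $d\geq1$. There exists a constant $C$ with the following property. For every $k$ and every nonzero complex polynomial $Q$ of degree at most $d$, at most $C$ normalized newforms $f$ of weight $k$ and level $N$ satisfy $Q(a_f(\ell_1),\ldots,a_f(\ell_s))=0$.
\end{Corollary}

\begin{proof}
Let $\mathcal N$ be the set of divisors of $(\ell_1\cdots\ell_s)^d$, and fix a character $\psi$ modulo $N$. On $S_k(N,\psi)$, the Hecke relations express $T_\ell^e$ as $T_{\ell^e}$ plus a combination of the $T_{\ell^i}$ with $i<e$. Hence $Q(T_{\ell_1},\ldots,T_{\ell_s})$ acts on this space as $\sum_{n\in\mathcal N}c_nT_n$, with coefficients that are not all zero. Distinct normalized newforms are linearly independent, so it remains to apply Theorem~\ref{main} and to sum over $\psi$.
\end{proof}

The coprimality assumption in these results cannot be dropped. For instance, on the newforms of even weight $k$ for $\Gamma_0(\ell)$, the $\ell$-th Hecke operator takes only the two values $\pm\ell^{k/2-1}$.

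\section{Replacing cusp forms with spherical harmonics}\label{section4}

The results of Section~\ref{section2} also apply to combinations of arbitrary rotations, with no arithmetic assumption on them. Let $g_1,\ldots,g_s\in\mathrm{SO}(3)$, let $\Sigma$ be the group they generate, and let $\mathcal H_l$ be the space of spherical harmonics of degree $l$ on $S^2$. For $c\in\C^s$, the formula
\[
(\theta_cf)(z)=\sum_{i=1}^sc_if(g_iz)
\]
defines an operator on each $\mathcal H_l$. It also defines an operator on the space $L^2(\Sigma)$ of square-summable functions on $\Sigma$.

We will use two published results. The first is Cassels' embedding theorem~\cite{cassels}: if $F$ is a finitely generated field of characteristic zero and finitely many nonzero elements of $F$ are given, then for infinitely many primes $p$ there is an embedding of $F$ in $\Q_p$ that sends these elements to units. The second is due to Guerrero S\'anchez and Souza~\cite{souza}: for fixed $c$ and $t$, the ratio $\dim\ker(\theta_c-t\mid\mathcal H_l)/(2l+1)$ converges to the von Neumann dimension of the kernel of $\theta_c-t$ on $L^2(\Sigma)$. It is needed only for the implication $(i)\Rightarrow(ii)$ below.

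\begin{Theorem}\label{sphere}
Let $g_1,\ldots,g_s\in\mathrm{SO}(3)$. There exists a constant $C$ such that, for all $c\in\C^s$ and all $t\in\C$, the following assertions are equivalent:
\begin{enumerate}\itemsep=0pt
\item[$(i)$] $\dim\ker(\theta_c-t\mid\mathcal H_l)\leq C$ for every $l\geq0$;
\item[$(ii)$] $t$ is not an eigenvalue of $\theta_c$ on $L^2(\Sigma)$.
\end{enumerate}
In particular, the eigenspaces of $\theta_c$ on the spaces $\mathcal H_l$ have bounded dimension if, and only if, $\theta_c$ has no eigenvalue on $L^2(\Sigma)$.
\end{Theorem}

\begin{proof}
If $t$ is an eigenvalue on $L^2(\Sigma)$, the von Neumann dimension mentioned above is positive, so the dimensions in $(i)$ are unbounded.

For the converse, let $\widetilde\Sigma\subset\mathrm{SU}(2)$ be the preimage of $\Sigma$. Apply Cassels' theorem to the nonzero entries of a finite set of generators of $\widetilde\Sigma$ and to the field they generate, choosing $p$ odd. Extend the embedding to an isomorphism between $\C$ and $\Omega$. Then $\widetilde\Sigma\subset \SL_2(\Z_p)$. Since $-I\notin H$, the group $\widetilde\Sigma\cap H$ projects isomorphically onto a normal subgroup $\Sigma_1$ of $\Sigma$, of finite index $v$, say. As a right $\mathrm{SU}(2)$-module, $\mathcal H_l$ is isomorphic to $V_{2l}$.

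Consider the induced module
\[
W_l=\mathcal H_l\otimes_{\C[\Sigma_1]}\C[\Sigma]\cong\mathcal H_l\otimes_\C\C[\Sigma_1\backslash\Sigma].
\]
It is unitary and contains $\mathcal H_l$. Choose coset representatives $\delta_1,\ldots,\delta_v$ for $\Sigma_1\backslash\Sigma$. If $\delta_ag_i=h\delta_b$ with $h\in\Sigma_1$, then $g_i$ sends $P\otimes\delta_a$ to $(P|h)\otimes\delta_b$. Hence $\theta_c-t$ acts on $W_l\cong V_{2l}^v$ through a $v\times v$ matrix $A(c,t)$ that is independent of $l$. Its entries lie in $\Omega\otimes E$, for a finite-dimensional subspace $E$ of $\Q_p[H]$ that is independent of $c$ and $t$. Let $C$ be the constant of Corollary~\ref{alternative} for $E$ and this matrix size. We have
\[
\dim\ker(\theta_c-t\mid\mathcal H_l)\leq\dim\ker(\theta_c-t\mid W_l)=\cok_{2l}A(c,t).
\]
So it suffices to show that $(ii)$ implies $(\cok_{2l}A(c,t))/(2l+1)\to0$.

We use the standard comparison of spectral measures that goes back to Kazhdan. If $g\in\Sigma$ is a rotation through an angle $\varphi\in(0,\pi]$, its normalized trace on $W_l$ is bounded in absolute value by
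\[
\Big|\frac{\sin((2l+1)\varphi/2)}{(2l+1)\sin(\varphi/2)}\Big| .
\]
This is the absolute value of a normalized Gegenbauer polynomial at an interior point, and it tends to $0$. Let $\nu_l$ be the normalized counting measure of the eigenvalues of $\Theta=(\theta_c-t)^*(\theta_c-t)$ on $W_l$. These measures are supported in a fixed compact interval. By the limit just noted, their moments converge to those of the spectral measure $\nu_\infty$ of $\Theta$ on $L^2(\Sigma)$, taken at the indicator function of the identity. Thus $\nu_l\to\nu_\infty$ weakly, and
\[
\limsup_{l\to\infty}\frac{\cok_{2l}A(c,t)}{v(2l+1)}=\limsup_{l\to\infty}\nu_l(\{0\})\leq\nu_\infty(\{0\}).
\]
Under $(ii)$, the right-hand side is zero. Corollary~\ref{alternative} now gives $(i)$.
\end{proof}

By a theorem of Linnell~\cite{linnell}, every nonzero element of the complex group ring of a free group acts injectively on the square-summable functions on that group. This leads to our last result, which applies to almost every tuple of rotations.

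\begin{Corollary}
Assume that $g_1,\ldots,g_s\in\mathrm{SO}(3)$ are distinct, different from the identity, and generate a free group. There exists a constant $C$ such that, for every nonzero $c\in\C^s$ and every $l\geq0$, all the eigenspaces of $\theta_c$ on $\mathcal H_l$ have dimension at most $C$.
\end{Corollary}

\begin{thebibliography}{99}\small

\bibitem{ardakov}
Ardakov K., Wadsley S., Verma modules for Iwasawa algebras are faithful, \textit{M\"unster J. Math.} \textbf{7} (2014), 5--26, arXiv:1308.5104.

\bibitem{calegari}
Calegari F., Sardari N.T., Vanishing Fourier coefficients of Hecke eigenforms, \textit{Math. Ann.} \textbf{381} (2021), 1197--1215.

\bibitem{cassels}
Cassels J.W.S., An embedding theorem for fields, \textit{Bull. Austral. Math. Soc.} \textbf{14} (1976), 193--198.

\bibitem{cdf}
Conrey J.B., Duke W., Farmer D.W., The distribution of the eigenvalues of Hecke operators, \textit{Acta Arith.} \textbf{78} (1997), 405--409.

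\bibitem{ddms}
Dixon J.D., du Sautoy M.P.F., Mann A., Segal D., Analytic pro-$p$ groups, 2nd ed., Cambridge University Press, Cambridge, 1999.

\bibitem{farkas}
Farkas D.R., Linnell P.A., Congruence subgroups and the Atiyah conjecture, \textit{Contemp. Math.} \textbf{420} (2006), 89--102.

\bibitem{fu}
Fu W., Sharp bounds for multiplicities of Bianchi modular forms, \textit{Ann. of Math.} \textbf{200} (2024), 123--152, arXiv:2201.11190.

\bibitem{gjs}
Gamburd A., Jakobson D., Sarnak P., Spectra of elements in the group ring of $\mathrm{SU}(2)$, \textit{J.~Eur. Math. Soc.} \textbf{1} (1999), 51--85.

\bibitem{gmp}
Guella J.C., Menegatto V.A., Peron A.P., Strictly positive definite kernels on a product of spheres~II, \textit{SIGMA} \textbf{12} (2016), 103, arXiv:1605.09775.

\bibitem{souza}
Guerrero S\'anchez L., Souza H., Asymptotics of rational representations for algebraic groups, arXiv:2405.17360.

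\bibitem{hecke}
Hecke E., \"Uber Modulfunktionen und die Dirichletschen Reihen mit Eulerscher Produktentwicklung.~I, \textit{Math. Ann.} \textbf{114} (1937), 1--28.

\bibitem{maeda}
Hida H., Maeda Y., Non-abelian base change for totally real fields, \textit{Pacific J. Math.} \textbf{181} (1997), 189--217.

\bibitem{linnell}
Linnell P.A., Division rings and group von Neumann algebras, \textit{Forum Math.} \textbf{5} (1993), 561--576.

\bibitem{lps}
Lubotzky A., Phillips R., Sarnak P., Hecke operators and distributing points on the sphere.~I, \textit{Comm. Pure Appl. Math.} \textbf{39} (1986), S149--S186.

\bibitem{miyake}
Miyake T., Modular forms, Springer-Verlag, Berlin, 1989.

\bibitem{murty}
Murty M.R., Sinha K., Effective equidistribution of eigenvalues of Hecke operators, \textit{J.~Number Theory} \textbf{129} (2009), 681--714.

\bibitem{sardari}
Sardari N.T., Bounds on the multiplicity of the Hecke eigenvalues, arXiv:1810.02014.

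\bibitem{serre}
Serre J.-P., R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$, \textit{J.~Amer. Math. Soc.} \textbf{10} (1997), 75--102.

\bibitem{shimura}
Shimura G., Introduction to the arithmetic theory of automorphic functions, Princeton University Press, Princeton, NJ, 1971.

\bibitem{wan}
Wan D., Dimension variation of classical and $p$-adic spaces of modular forms, \textit{Invent. Math.} \textbf{133} (1998), 449--463.

\end{thebibliography}

\end{document}
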